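\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\n}{\mathbf n}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathsf p}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\title{The shifted critical window of the Ising model\\with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
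\begin{abstract}
For the nearest-neighbour Ising model in a cube of side $L$ with free
boundary conditions, we locate the critical window in every dimension
$d\ge5$. It lies on the low-temperature side of the bulk critical point,
at distance of order $L^{-2}$, and has width of order $L^{-d/2}$.
Inside it the rescaled magnetization converges to the law with density
proportional to $\exp(-y^4/4+sy^2/2)$, and the two-point function has a
plateau shaped by a single eigenvector. For $d\ge5$ this proves the shift
and the limit law conjectured by Liu, Panis and Slade, with two
nonuniversal amplitudes determined up to bounded factors. The proof
probes the box with a field of order $L^{-3d/4}$, derives a pointwise
cavity equation for the response, and crosses the window with Pei's
positive-series tilt.
\end{abstract}

\section{Introduction and statements}

Above four dimensions, the boundary condition decides where a finite
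Ising system becomes critical. In a cube of side $L$ with free boundary,
the susceptibility at the bulk critical point $\beta_c$ has order only
$L^2$~\cite{CJN}. Physical arguments and simulations~\cite{RGP,BKW,WY}
place the transition at distance of order $L^{-2}$ from $\beta_c$, in a
much narrower window of width $L^{-d/2}$. Liu, Panis and
Slade~\cite[Conjecture~1.6]{LPS} conjectured that in this window the
magnetization has the quartic law of Br\'ezin and Zinn-Justin~\cite{BZ}
and the two-point function has a plateau. The corresponding statements
are theorems for the weakly coupled hierarchical $|\varphi|^4$
model~\cite{MPS,PS}. On the Euclidean lattice, the results
of~\cite{LPS,Park} concern the torus, whose window sits at $\beta_c$.
We establish the shifted window for the nearest-neighbour model,
with no small parameter.

Fix $d\ge5$. Let $|x|$ be the supremum norm, $[x]=1+|x|$,
$\Lambda_r=\{x\in\Z^d:|x|\le r\}$, $\Lambda=\Lambda_L$ and $N=|\Lambda|$.
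Brackets denote expectation under the measure proportional to
\[
 \exp\Big\{\beta\sum_{uv\subset\Lambda,\ u\sim v}\sigma_u\sigma_v+hM\Big\},
 \qquad M=\sum_{v\in\Lambda}\sigma_v,\quad \sigma\in\{-1,1\}^\Lambda .
\]
Put $\tau(x,y)=\av{\sigma_x\sigma_y}$ and $m_v=\av{\sigma_v}$.
In zero field let $\chi_v=\sum_u\tau(v,u)$, with average
$\chi=\av{M^2}/N$ and maximum $\chi^+$. Let $\nu_s$ be the probability
measure on $\R$ with density proportional to $\exp(-y^4/4+sy^2/2)$.

\begin{theorem}\label{thm:law}
There are sequences
\[
 \hat\beta_L-\beta_c\asymp L^{-2},\qquad
 \omega_L\asymp N^{-1/2},\qquad M_L\asymp N^{3/4}
\]
with the following property. For every $s\in\R$, at
$\beta=\hat\beta_L+s\omega_L$ and $h=0$, the law of $M/M_L$ converges
to $\nu_s$, together with its moment generating function.
\end{theorem}

Let $T$ be the matrix $\tau$ of the box at $\beta=\beta_c$, $h=0$.
Write $(f,f')=N^{-1}\sum_vf(v)f'(v)$, and let $\phi>0$ be the Perron
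eigenvector of $T$ with $(\phi,\phi)=1$. It is bounded, and it is bounded
below on $\Lambda_{(1-\eta)L}$ for each $\eta>0$ (Lemma~\ref{lem:gap}).

\begin{theorem}\label{thm:plateau}
At $\beta=\hat\beta_L+s\omega_L$ and $h=0$, we have
$\tau(x,y)\le C_s([x-y]^{2-d}+N^{-1/2})$ for all $x,y\in\Lambda$, and
\[
 \max_x\sum_y\Big|\tau(x,y)-\frac{\chi}{N}\,
       \frac{\phi(x)\phi(y)}{(\phi,1)^2}\Big|=o(\chi).
\]
\end{theorem}

Convergence of moments gives the universal quantities.
\begin{corollary}
At $\beta=\hat\beta_L+s\omega_L$,
$\chi\sim N^{-1}M_L^2\int y^2\,d\nu_s\asymp L^{d/2}$. At $s=0$,
\[
 \av{M^4}/\av{M^2}^2\longrightarrow\Gamma(1/4)^4/(8\pi^2)=2.188\ldots
\]
\end{corollary}

Three parts of the conjecture are not reached. It takes the amplitudes
$\omega_L\sqrt N$ and $M_LN^{-3/4}$ to be constants, whereas we only keep
them between positive constants. It states a flat, pointwise plateau,
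whereas ours carries the profile $\phi$ and is proved in $\ell^1$.
It also includes $d=4$, which we do not treat.

The scheme comes from Pei~\cite{Pei}, who bounds the critical
susceptibility of bounded-degree graphs by applying a field of order
$N^{-3/4}$, controlling each $m_v$ by a cavity inequality, and using
$h\chi_v\le m_v(h)\av{e^{hM}}_{h=0}$. We replace the tree recursion by a
two-sided cavity equation whose kernel is a multiple of $T$. Its local
input is the mixing theorem of Aizenman and Duminil-Copin~\cite{ADC} and
the incipient infinite current of Panis~\cite{Pan}. The equation locates
the window and shows that the response is proportional to $\phi$, even
after a cluster has been deleted. It follows that changing $\beta$ tilts
the limit law by $e^{\kappa sy^2}$. As in Newman's study of Gaussian
tilts~\cite{New}, the Lee--Yang property then constrains the law, and a
sixth-cumulant bound makes it quartic. This gives a pointwise cube-root
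bound on the magnetization, which Pei's inequality turns into a
susceptibility bound throughout the window.

\section{Currents and first bounds}

We use the Griffiths and GHS inequalities freely. A field $h_v\ge0$ is
treated as the coupling of an edge from $v$ to a ghost vertex $\g$, so
$m_v=\tau(v,\g)$. A superscript $\setminus S$ means that the vertices of
$S$ are deleted; a correlation involving a deleted vertex is zero.
We write $\Lambda_r(z)=z+\Lambda_r$ and
$\partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-1}$, and $B_r$ is the edge
set of $\Lambda_r$.

A current $\n$ on a finite ferromagnet $G$ has weight
$\wt(\n)=\prod_eJ_e^{\n_e}/\n_e!$, and its sources $\partial\n$ are its
vertices of odd degree. Let $\W_G^A$ be $\wt$ restricted to
$\partial\n=A$ and divided by the total sourceless weight. Its mass is
$\av{\sigma_A}_G$. If $H$ has smaller couplings than $G$, split each edge
of $G$ into an edge of $H$ and a parallel \emph{extra} edge of coupling
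$J'$. Under $\W_{G,H}^{A,A'}=\W_G^A\otimes\W_H^{A'}$ the currents are
$\n,\n'$, and an $H$-cluster is a component of $\n+\n'$ on the edges of
$H$. When $H=G$ we omit the graphs and write $\C(x)$ for the cluster of $x$.

Let $\mathcal F_D$ be the event that each $H$-cluster contains an even
number of points of $D$. The switching lemma~\cite{Aiz,ADS} says that on
$\mathcal F_D$ the sources $(A,A')$ may be replaced by
$(A\triangle D,A'\triangle D)$ without changing the weight of any event
determined by $\n+\n'$. We need these standard consequences
(\cite{Aiz} and \cite[Proposition~A.3]{ADC}), in which $U_4\le0$ is the
Ursell function:
\begin{align}
 \W_{G,H}^{A,\emptyset}[\mathcal F_D]
   &=\av{\sigma_A\sigma_D}_G\av{\sigma_D}_H,\label{eq:sw}\\
 \av{\sigma_A\sigma_b}
   &\le\sum_{a\in A}\tau(a,b)\av{\sigma_{A\setminus a}},\label{eq:gauss}\\
 |U_4(x_1,\dots,x_4)|=2\W^{x_1x_2,x_3x_4}[x_1\con x_3]
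   &\le2\sum_w\prod_i\tau(x_i,w),\label{eq:tree}\\
 \W^{xy,\emptyset}[u,v\in\C(x)]
   &\le\tau(u,v)\{\tau(x,u)\tau(v,y)+\tau(x,v)\tau(u,y)\}.\label{eq:two}
\end{align}
Lowering a positive current on an edge $e$ by one bounds its weight by
$J_e$ times the new weight. If $x$ and $y$ lie in different $H$-clusters
under $\W_{G,H}^{xy,\emptyset}$, an extra edge with odd current leaves the
$H$-cluster of $x$. Lowering it and using \eqref{eq:sw} gives the
Simon--Lieb inequality and its special case for deletion:
\begin{align}
 \tau_G(x,y)&\le\tau_H(x,y)+\sum_{(z,z')}\tau_H(x,z)J'_{zz'}\tau_G(z',y),
   \label{eq:SL}\\
 \tau(x,y)-\tau^{\setminus S}(x,y)&\le C\sum_{w\in S}\tau(x,w)\tau(w,y).
   \label{eq:del}
\end{align}

On $\Z^d$ there is a unique Gibbs state $\mu$ at $\beta_c$~\cite{ADS}, and
$\mu(\sigma_0\sigma_x)\asymp[x]^{2-d}$~\cite{FSS,DP}. For $\beta<\beta_c$
the two-point function of the state $\mu_\beta$ decays
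exponentially~\cite{ABF} and has sum at most
$C/(\beta_c-\beta)$~\cite{Aiz}. Given the critical two-point bounds,
Camia, Jiang and Newman~\cite{CJN} prove that, for some $c>0$,
\begin{equation}\label{eq:CJN}
 T(x,y)\ge c[x-y]^{2-d}\qquad\text{if }
 [x-y]\le c\operatorname{dist}(x,\Lambda^c).
\end{equation}
From now on $\eps=\beta-\beta_c$.

\begin{lemma}\label{lem:first}
Let $0\le\eps\le\Theta L^{-2}$. With constants depending on $\Theta$,
in zero field
\[
 \tau(x,y)\le C([x-y]^{2-d}+\chi/N),\qquad cL^2\le\chi\le\chi^+\le C\chi,
\]
and in field $h$ we have $\max_vm_v\le C(hL^2+(m,1))$.
If $\Theta$ is small, then $\chi\le CL^2$.
\end{lemma}
\begin{proof}
The matrix $D(x,y)=L^{-2}[x-y]^{2-d}$ on $\Lambda$ has bounded row sums
and satisfies $D^2\le CD$ and $D^d\le C/N$ entrywise. By \eqref{eq:SL},
$\tau\le CL^2D+C\Theta D\tau$ and $m\le ChL^2+C\Theta Dm$.
For small $\Theta$, taking row sums gives $\chi^+\le CL^2$.
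In general, $d$ iterations give the bound on $m$ and
$\tau(x,y)\le C[x-y]^{2-d}+C\chi_y/N$. Summing over $y$ yields
$\chi^+\le C(L^2+\chi)$, and \eqref{eq:CJN} gives $\chi\ge cL^2$.
\end{proof}

Call the parameters \emph{regular} if, for a fixed $\Theta$,
\[
 0\le\eps\le\Theta L^{-2},\qquad\chi\le\Theta\sqrt N,\qquad
 0\le h_v\le h\le\Theta N^{-3/4}.
\]
Errors $o(1)$ refer to $L\to\infty$ with auxiliary radii fixed, and are
uniform over regular parameters. By GHS and Lemma~\ref{lem:first},
\begin{equation}\label{eq:regular}
 m_v\le h\chi^+\le CN^{-1/4},\qquad
 \tau(x,y)\le C([x-y]^{2-d}+N^{-1/2}).
\end{equation}
Since $L^2=o(\sqrt N)$, Cauchy--Schwarz gives, for all $q,w$,
\begin{equation}\label{eq:bubble}
 \sum_{z:\,|z-w|\ge R}T(q,z)\tau(z,w)\le C(1+R)^{(4-d)/2}+o(1).
\end{equation}
For $A\subset\Lambda_r(z)$ and $k\ge2r$, summing \eqref{eq:sw} and
\eqref{eq:gauss} over endpoints gives, in every subgraph,
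\begin{equation}\label{eq:long}
 \W^A\big[\Lambda_r(z)\con\partial\Lambda_k(z)\cup\{\g\}\big]
 \le C_rk^{3-d}+o(1).
\end{equation}

\begin{lemma}\label{lem:gap}
The two largest eigenvalues of $T$ satisfy $\lambda_1\asymp L^2$ and
$\lambda_2\le(1-c)\lambda_1$. Also $\phi\le C$, and $\phi\ge c_\eta>0$ on
$\Lambda_{(1-\eta)L}$.
\end{lemma}
\begin{proof}
The order of $\lambda_1$ follows from $T\le CL^2D$ and \eqref{eq:CJN}.
Chaining \eqref{eq:CJN} gives $k=k(\eta)$ with
$(T/\lambda_1)^k\ge c_\eta/N$ on $\Lambda_{(1-\eta)L}^2$.
Let $f$ be a normalized eigenvector with eigenvalue at least $\lambda_1/2$.
The bound $D^d\le C/N$ gives $|f|\le C$. Hence $|f|$ has sum at least $cN$
on $\Lambda_{(1-\eta)L}$ for small $\eta$. For $f=\phi$ this proves the lower
bound. If $f\perp\phi$, then $(f^+,\phi)=(f^-,\phi)\ge c$, so both $f^+$ and
$f^-$ have sum at least $cN$ on $\Lambda_{(1-\eta)L}$, after decreasing
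$\eta$. Therefore
$(f,T^kf)=(|f|,T^k|f|)-4(f^+,T^kf^-)\le(1-c)\lambda_1^k$.
\end{proof}

\section{The local law of a long current}

Let $\mathbf P_\beta^{0y}$ be the law of a current on $\Z^d$ with sources
$0,y$. We use the mixing theorem of~\cite{ADC} as stated
in~\cite[Section~2]{Pan}. Given $r$ and $\eta>0$, there are $r'$ and
$\beta'<\beta_c$ such that
\[
 |\mathbf P_\beta^{0y}[E\cap F]-\mathbf P_\beta^{0y}[E]\mathbf P_\beta^{0y}[F]|\le\eta,
 \qquad|\mathbf P_\beta^{0y}[E]-\mathbf P_\beta^{0y'}[E]|\le\eta
\]
for $\beta'\le\beta\le\beta_c$, $y,y'\notin\Lambda_{r'}$, events $E$ inside
$\Lambda_r$, and events $F$ outside $\Lambda_{r'}$. Thus
$\mathbf P_\beta^{0y}$ has a local limit $Q^0$ as $y\to\infty$ and
$\beta\uparrow\beta_c$, and $Q^0$ has trivial tail. Let $Q^u$ be its
translate by $u$.

For a finite edge set $B$ put $\mathcal H_B=\sum_{uv\in B}\sigma_u\sigma_v$.
For a finite vertex set $A$ of odd size, the same convergence gives the limit
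\[
 \Psi_*(B,A)=\lim\frac{\mu_\beta(\sigma_A\sigma_ye^{-\beta\mathcal H_B})}
                     {\mu_\beta(\sigma_0\sigma_y)},\qquad
 Q^u[\n|_B=\mathbf k]=\wt(\mathbf k)\Psi_*(B,u\triangle\partial\mathbf k).
\]
Here $\Psi_*(\emptyset,u)=1$, since this function of $u$ is multiplicative
and even. Call $\Psi\ge0$ \emph{consistent} if, for $B\subset B'$,
\[
 \Psi(B,A)=\sum_{\mathbf k\text{ on }B'\setminus B}
           \wt(\mathbf k)\Psi(B',A\triangle\partial\mathbf k),
\]
with weights at $\beta_c$. Such a function defines measures on currents
by the same formula as $\Psi_*$.

\begin{lemma}\label{lem:extreme}
A consistent $\Psi\le C\Psi_*$ is a multiple of $\Psi_*$.
\end{lemma}
\begin{proof}
The measure defined by $\Psi$ with source $0$ has a bounded density with
respect to $Q^0$. On the edges $B_k$ this density is
$\Psi(B_k,S)/\Psi_*(B_k,S)$, where $S=0\triangle\partial(\n|_{B_k})$.
Since $\partial\n=\{0\}$ almost surely, $S$ is also determined by the edges
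outside $B_k$. The martingale limit is therefore tail measurable, hence
constant. Every odd $A\subset\Lambda_k$ equals
$0\triangle\partial\mathbf k$ for some $\mathbf k$ on $B_k$, so the claim follows.
\end{proof}

\begin{proposition}\label{prop:local}
Let $G_L$ be finite ferromagnets that agree with $\Z^d$ on
$\Lambda_{k_L}$, where $k_L\to\infty$, with coupling tending to $\beta_c$
and fields in $[0,h_L]$ there, $h_L\to0$. Let
$\psi_L(f)=\sum_b c_L(b)\av{f\sigma_b}$, with $c_L\ge0$ supported outside
$\Lambda_{k_L}$. Suppose $\psi_L(\sigma_u)\le C$ on $\Lambda_{k_L}$ and
$h_L\psi_L(\sigma_\g)\to0$. Then for fixed $B,A$,
\[
 \psi_L(\sigma_Ae^{-\beta\mathcal H_B})=\psi_L(\sigma_0)\Psi_*(B,A)+o(1).
\]
\end{proposition}
\begin{proof}
The left side is bounded by \eqref{eq:gauss}, and its subsequential limits
are consistent. By Lemma~\ref{lem:extreme} it suffices to bound them by
$C\Psi_*$, with $C$ independent of $B,A$. Let $G$ be $G_L$ without the
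edges $B$. Let $H$ be $\Lambda_k$ without $B$, with coupling $\beta_c-\eta$
and no field.

Under $\W_{G,H}^{A\triangle b,\emptyset}$ some $H$-cluster contains an odd
number of points of $A$. An extra edge $zz'$ with odd current leaves it,
and we lower that current. If this is the only such cluster, then
$\mathcal F_{A\triangle z}$ holds, and \eqref{eq:sw} bounds the weight by
$J'_{zz'}\av{\sigma_A\sigma_z}_H\tau_G(z',b)$.

Otherwise take $a\in A$ in the cluster of $z$, and $a'\in A$ in another
such cluster $K$. Switch $\{a,z\}$ to $\n'$. For fixed $\n$, condition on
$K$ and remove the sources of $\n'$, at a cost of at most $\tau_H(a,z)$.
The event $\mathcal F_{A\setminus a}$ still fails. By \eqref{eq:sw} the
weight for given $a,a'$ is at most
\[
 J'_{zz'}\tau_H(a,z)\big\{\av{\sigma_{A\setminus a}\sigma_{z'}\sigma_b}_G
       -\av{\sigma_{A\setminus a}}_H\tau_G(z',b)\big\}.
\]
Sum against $c_L$ and apply \eqref{eq:gauss}. Ghost edges contribute $o(1)$.
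With $\Delta=\max_a(\av{\sigma_{A\setminus a}}_G-\av{\sigma_{A\setminus a}}_H)$
we obtain
\[
 \sum_bc_L(b)\av{\sigma_A\sigma_b}_G\le o(1)+C\sum_{z\sim z'}J'_{zz'}
 \Big\{\av{\sigma_A\sigma_z}_H+C_A\sum_{a,a'\in A}\tau_H(a,z)
        \big(\Delta+\tau_G(a',z')\big)\Big\}.
\]
Let $L\to\infty$, then $k\to\infty$, then $\eta\to0$. The states of $G_L$
converge locally to $\mu$, so $\Delta\to0$. Edges leaving $\Lambda_k$ drop
out by exponential decay, and the other extra couplings tend to $\eta$ in
the first limit. The second term vanishes because
$\eta\sum_z\mu_{\beta_c-\eta}(\sigma_0\sigma_z)\le C$ and
$\sum_z[z]^{4-2d}<\infty$. By the same bound the first term is at most
$C\Psi_*(B,A)/\mu(e^{-\beta_c\mathcal H_B})$ in the limit. Multiplication by
$\av{e^{-\beta\mathcal H_B}}$ completes the proof.
\end{proof}

We need two local constants. Put $\p(y)=Q^0\otimes Q^y[0\ncon y]$.
For a finite set $S$ let $B(S)$ be the edges touching it, and put
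$\theta(S)=\Psi_*(B(S),e_1)/\mu(e^{-\beta_c\mathcal H_{B(S)}})$. This is the
limiting factor by which deleting $S$ reduces the correlation of $e_1$
with a distant point, so it decreases in $S$. Add an independent
sourceless critical current to a sample of $Q^0$, and let $S_{R,k}$ be the
set of points of $\Lambda_R$ joined to $0$ inside $\Lambda_k$. Define
$\p_{R,k}=\mathbb E\,\theta(S_{R,k})$ and $\p_0=\lim_R\lim_k\p_{R,k}$.

\begin{lemma}\label{lem:constants}
We have $\p_0>0$, $\p(e_1)>0$, and $\p(y)\to1$ as $y\to\infty$.
\end{lemma}
\begin{proof}
By~\cite[Theorem~1.5]{Pan}, independent critical currents with sources
$\{0,x\}$ and $\{e_1,x'\}$ leave $0$ and $e_1$ disconnected with probability
at least some $c_0>0$, once $|x|,|x'|,|x-x'|$ are large. Hence
$\p(e_1)\ge c_0$. Conditioning on the cluster of $0$, which is finite,
writes this probability as the mean of
$\tau^{\setminus\C(0)}(e_1,x')/\tau(e_1,x')$ under sources $\{0,x\}$ and
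$\emptyset$. As $\C(0)\supset S_{R,k}$, we get $\p_{R,k}\ge c_0$.
Finally, \eqref{eq:tree} with far sources $\pm ne_1$, $n\to\infty$, gives
$1-\p(y)\le C[y]^{4-d}$.
\end{proof}

\section{A cavity equation in the box}

Put $\K=2d\p_0\eps T$. For $U\subset\Lambda$ let
$E_U(v)=\sum_{u\in U}T(v,u)$.

\begin{proposition}\label{prop:cavity}
Let the parameters be regular, $h>0$ and $|U|\le\sqrt N\log N$.
Then $\psi(v)=m_v^{\setminus U}/(h\chi^+)$ satisfies, uniformly in $v$ and $U$,
\[
 -CE_U(v)-o(1)\le\psi(v)-\K\psi(v)\le CL^2/\chi^++CE_U(v)+o(1).
\]
\end{proposition}
\begin{proof}
Since $0\le\psi\le1$, we may assume $v\notin U$. Let $G$ be the model on
$\Lambda\setminus U$, and write $m$ for its magnetization. Let $H$ be the
same lattice graph at $\beta_c$ with no field. Then $\tau_H\le T$, and the
extra edges have coupling $\eps$ or go to $\g$. Let $S$ be the $H$-cluster
of $v$, and let $\mathcal D$ be the set of extra edges leaving $S$ with odd
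current.

\emph{Cutting the current.}
Under $\W_{G,H}^{v\g,\emptyset}$, which has mass $m_v$, the size of
$\mathcal D$ is odd. Condition on $S$ and on the currents on all edges
touching it. If $e^+$ is the outer endpoint of $e$, the remaining sum
contributes the factor
\[
 \Big\langle\sigma_\g\prod_{e\in\mathcal D}\sigma_{e^+}\Big\rangle^{\setminus S}
 \le\sum_{e\in\mathcal D}m_{e^+}^{\setminus S}
   \Big\langle\prod_{e'\in\mathcal D\setminus e}\sigma_{e'^+}\Big\rangle^{\setminus S},
\]
by \eqref{eq:gauss}, with equality when $|\mathcal D|=1$. In the term
$e=zz'$, change the current on $e$ from odd to even. This extracts a factor
$\tanh J'_e$ and leaves $\n$ with sources $v,z$. Switch these to $\n'$.
Writing $\W_z=\W_{G,H}^{\emptyset,vz}$, we obtain
\begin{equation}\label{eq:cut}
 \tanh\eps\sum_{z\sim z'}\W_z\big[m_{z'}^{\setminus S}\mathbf 1_{\mathcal D=\emptyset}\big]
 \le m_v\le ChL^2+\tanh\eps\sum_{z\sim z'}\W_z\big[m_{z'}^{\setminus S}\big].
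\end{equation}
The term $ChL^2$ accounts for $z'=\g$, and the sums run over ordered pairs.

We use two estimates on these measures. Fix $\n$ and a vertex $w$, and
condition on the $H$-cluster $K$ of $w$. This gives
$\W_H^{vz}[w\notin S]=\W_H^\emptyset[\tau_H^{\setminus K}(v,z)]$.
Hence, by \eqref{eq:del},
\begin{equation}\label{eq:hit}
 \W_H^{vz}[w\in S]\le C\sum_qT(v,q)T(q,z)\,\W_H^\emptyset[q\in K].
\end{equation}
Next let $\mathcal A_k(a,z)$ be the event that $\n$ does not join $a$ to $z$
by edges of $H$ inside $\Lambda_k(z)$. If $\partial\n=\{a,z\}$, this forces
$\n$ to reach $\partial\Lambda_k(z)$ or to use an extra edge touching
$\Lambda_k(z)$. By \eqref{eq:long},
\begin{equation}\label{eq:near}
 \W_G^{az}[\mathcal A_k(a,z)]\le C_Rk^{3-d}+o(1)\qquad(|a-z|\le R).
\end{equation}

\emph{Removing the indicator.}
If $ww'\in\mathcal D$ with $w\in S$, lower its current. Then
$\partial\n=\{w,w'\}$, and $\mathcal A_k(w',w)$ holds when $w'\ne\g$.
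Apply \eqref{eq:hit}, and then either \eqref{eq:sw} or \eqref{eq:near}:
\[
 \W_z[\mathcal D\ne\emptyset]\le C\sum_qT(v,q)T(q,z)
 \Big(\eps\sum_{w\sim w'}\min\{T(q,w)\tau(q,w'),\,Ck^{3-d}+o(1)\}
      +hL^2m_q\Big).
\]
By \eqref{eq:bubble} and the freedom in $k$, the sum over $w\sim w'$ tends
to zero uniformly in $q$. The last parenthesis is thus $o(L^{-2})$, because
$L^2/N=o(L^{-2})$. Consequently
$\eps\sum_z\W_z[\mathcal D\ne\emptyset]=o(1)$.

\emph{Localizing the cluster.}
Let $S_{R,k}(z)\subset S$ consist of the points of $\Lambda_R(z)$ joined to
$z$ by edges of $H$ inside $\Lambda_k(z)$. By \eqref{eq:del},
\[
 0\le\frac{m_{z'}^{\setminus S_{R,k}(z)}-m_{z'}^{\setminus S}}{h\chi^+}
 \le\mathbf 1\{S\cap\Lambda_R(z)\ne S_{R,k}(z)\}
      +C\sum_{w\in S\setminus\Lambda_R(z)}\tau(z',w).
\]
If a point $a$ witnesses the first event, switch $\{a,z\}$ and use
\eqref{eq:near}. After applying $\eps\sum_{z\sim z'}\W_z$, this term is at
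most $C_Rk^{3-d}+o(1)$. By \eqref{eq:hit} and \eqref{eq:sw}, the second
term contributes at most
\[
 C\eps\sum_qT(v,q)\sum_wT(q,w)\tau(q,w)
       \sum_{z:\,|z-w|>R}T(q,z)\max_{z'\sim z}\tau(z',w)
 \le CR^{(4-d)/2}+o(1).
\]

\emph{Factorization.}
Choose $\ell_L\to\infty$ slowly. Discard the points $z$ within $\eta L$ of
$v$, and the $o(N)$ points within $\ell_L$ of $U\cup\Lambda^c$. Their
contribution to $\eps\sum_zT(v,z)$ is at most $C\eta^2+o(1)$.
Around each remaining $z$, Proposition~\ref{prop:local} applies to the
functionals $L^{d-2}\av{f\sigma_v}_H$ and $\av{f\sigma_\g}_G/(h\chi^+)$.
The first gives the local law of $\n'$, and the second gives the effect
of deleting a fixed set near $z'$. The sourceless current $\n$ converges
locally to the critical one. Therefore
\[
 \W_z\big[m_{z'}^{\setminus S_{R,k}(z)}\big]/(h\chi^+)
 =\p_{R,k}\,\tau_H(v,z)\psi(z)+o(L^{2-d}).
\]
Finally, \eqref{eq:del} gives $\eps\sum_z(T-\tau_H)(v,z)\le CE_U(v)$.
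Insert these estimates in \eqref{eq:cut}, and let $L\to\infty$,
$\eta\to0$, $k\to\infty$ and $R\to\infty$ in that order.
\end{proof}

Letting $h\to0$ extends the proposition to the zero-field responses
$\sum_x\tau^{\setminus U}(v,x)f(x)/\chi^+$ with $0\le f\le1$.
Take $U=\emptyset$ and $f=1$, so that $\psi(v)=\chi_v/\chi^+$.
Lemmas~\ref{lem:first} and~\ref{lem:gap} give $(\phi,\psi)\ge c$.
Pairing the lower bound with $\phi$ shows that
$2d\p_0\eps\lambda_1\le1+o(1)$ for regular parameters.
As $\lambda_1\asymp L^2$, there is a constant $\Theta_0$ with
$\chi(\beta_c+\Theta_0L^{-2})>\sqrt N$ for all large $L$.

Fix a small $\delta\in(0,1]$, to be chosen in Section~\ref{sec:quartic},
and define $\beta_*=\beta_*(L)$ by $\chi(\beta_*)=\delta\sqrt N$.
At $\beta_*$ the term $L^2/\chi^+$ vanishes in the limit, so the two
bounds together give
\begin{equation}\label{eq:shift}
 \beta_*-\beta_c\sim(2d\p_0\lambda_1)^{-1}\asymp L^{-2}.
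\end{equation}
We now write $\beta=\beta_*+sN^{-1/2}$. Call $s$ \emph{regular} along a
sequence of boxes if $\chi=O(\sqrt N)$ there. Every $s\le0$ is regular.

\begin{corollary}\label{cor:rank}
Let $s$ be regular and $|U|\le\sqrt N\log N$. Let $\psi(v)$ be either
$m_v^{\setminus U}/(h\sqrt N)$ with $0<h=O(N^{-3/4})$, or the zero-field
response $N^{-1/2}\sum_x\tau^{\setminus U}(v,x)f(x)$ with $0\le f\le1$. Then
\[
 |\psi(v)-(\phi,\psi)\phi(v)|\le CE_U(v)+o(1).
\]
\end{corollary}
\begin{proof}
The error $e=\psi-\K\psi$ is bounded and satisfies $|e|\le CE_U+o(1)$.
Since $(E_U,1)\le CL^2|U|/N\to0$, we have $(e,e)\to0$. By \eqref{eq:shift},
the top eigenvalue of $\K$ tends to one. Lemma~\ref{lem:gap} then shows
that $\psi^\perp=\psi-(\phi,\psi)\phi$ tends to zero in mean square.
It is bounded, so $\K\psi^\perp\to0$ uniformly. Now use
$\psi^\perp=\K\psi^\perp+e-(\phi,e)\phi$.
\end{proof}

Applying this and Proposition~\ref{prop:local} to $\chi_v/\sqrt N$ at
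$\beta_*$ shows that, for fixed $y$,
\begin{equation}\label{eq:smooth}
 \phi(u+y)=\phi(u)+o(1)\qquad\text{if }\operatorname{dist}(u,\Lambda^c)\to\infty.
\end{equation}

\section{Energy and squared magnetization}

Let $s$ be regular and $h=\xi N^{-3/4}$, with $\xi>0$ fixed. Define
\[
 \W_1^A=N^{-1/2}\sum_{x\in\Lambda}\W^{A\triangle x},\qquad
 \W_2^A=N^{1/4}\W^{A\triangle\g},\qquad
 \Pi(u,v)=\W_1^u\otimes\W_2^v[u\ncon v].
\]
By \eqref{eq:regular}, $\Pi\le C$. The covariance of $\sigma_u\sigma_v$ and
$\sigma_x\sigma_\g$ is the weight of $\{x\ncon\g\}$ under sources
$\{u,v\}\triangle\{x,\g\}$ and $\emptyset$. On that event exactly one of
$u,v$ is joined to $\g$. Switching gives
\begin{equation}\label{eq:cov}
 \av{\sigma_u\sigma_v;M}=N^{1/4}\{\Pi(u,v)+\Pi(v,u)\}.
\end{equation}

\begin{proposition}\label{prop:energy}
Put $\gamma=N^{-2}\sum_{u,v}\phi(u)\phi(v)\Pi(u,v)$. Then
\begin{enumerate}
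\item $\Pi(u,v)=\gamma\phi(u)\phi(v)+O([u-v]^{4-d})+o(1)$ uniformly in $u,v$;
\item $\Pi(u,v)=\p(e_1)\gamma\phi(u)^2+o(1)$ if $u\sim v$ and
$\operatorname{dist}(u,\Lambda^c)\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Conditioning on the cluster of $u$, or on that of $v$, gives
\[
 \Pi(u,v)=\W_1^u\otimes\W^\emptyset\big[N^{1/4}m_v^{\setminus\C(u)}\big]
 =\W_2^v\otimes\W^\emptyset\Big[N^{-1/2}\sum_x\tau^{\setminus\C(v)}(u,x)\Big].
\]
The first integrand is zero if $\g\in\C(u)$. The second is a zero-field
response, since $\g\in\C(v)$. By \eqref{eq:sw}, the event $w\in\C(u)$ has
weight at most $C\tau(u,w)$ in the first measure. So clusters larger than
$\sqrt N\log N$ have weight $o(1)$, and the integral of $E_{\C(u)}(v)$ is at
most $C[u-v]^{4-d}+o(1)$. The second measure obeys the same bounds.
Apply Corollary~\ref{cor:rank} first in $v$ and then in $u$. This proves
the first assertion.

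For the second, translate $u$ to $0$ and pass to a subsequence along which
the countably many quantities below converge. Terms with $x$ in a slowly
growing box have negligible weight, so Proposition~\ref{prop:local} applies
to $\W_1$ and $\W_2$. Let $\mathcal E_r$ be the event that $x$ and $\g$ are
not joined by edges outside $B_r$. It increases with $r$. For edge sets
$B,B'\subset B_r$, consider
\[
 \W_1^{A}\otimes\W_2^{A'}\big[\mathcal E_r,\ \n_1|_{B}=0,\ \n_2|_{B'}=0\big].
\]
Let $L\to\infty$ and then $r\to\infty$. Since $\mathcal E_r$ ignores $B_r$,
the limit is consistent in $(B,A)$ and in $(B',A')$. It is at most
$C\Psi_*(B,A)\Psi_*(B',A')$. Two applications of Lemma~\ref{lem:extreme}
show that it equals $\gamma'\Psi_*(B,A)\Psi_*(B',A')$ for a constant
$\gamma'$. Thus, for each $y\ne0$, the local limit $\mathbf Q_r$ of
$\W_1^0\otimes\W_2^y$ restricted to $\mathcal E_r$ increases to
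$\gamma'Q^0\otimes Q^y$.

We claim that on $\mathcal E_r$, apart from weight $C_rk^{3-d}+o(1)$, any
two points of $\Lambda_r$ that are joined off $B_r$ are so joined inside
$\Lambda_k$. Sum over the currents on $B_r$. What remains is a pair of
currents off $B_r$, each with one far source and its other sources in
$\Lambda_r$. Let $a,a'$ violate the claim, and let $K$ be the cluster of $a$
inside $\Lambda_k$. The full cluster of $a$ misses the far source $b$ of one
current, say $\n_i$. After switching $\{a,a'\}$ if necessary, $K$ contains
an odd number of sources of $\n_i$. Then $\n_i$ alone has a cluster that
avoids $b$ and joins $\Lambda_r$ to $\partial\Lambda_k\cup\{\g\}$.
Condition on the cluster of $b$ in $\n_i$. The rest of $\n_i$ has all its
sources in $\Lambda_r$. By \eqref{eq:long}, the weight is at most
$C_rk^{3-d}+o(1)$ times the weight with those sources removed, which is
bounded by \eqref{eq:gauss} and \eqref{eq:regular}. This proves the claim.

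The event $\{0\ncon y\}=\{x\ncon\g\}$ lies in $\mathcal E_r$, and by the
claim it is asymptotically local on $\mathcal E_r$. Hence
$\Pi(0,y)\to\mathbf Q_r[0\ncon y]$ for every $r\ge|y|$. Letting $r\to\infty$
gives $\Pi(0,y)\to\gamma'\p(y)$. For large $y$, compare this with the first
assertion, using \eqref{eq:smooth} and $\p(y)\to1$. We find
$\gamma'=\lim\gamma\phi(u)^2$. Taking $y$ adjacent to $0$ finishes the proof.
\end{proof}

Put $X=M/N^{3/4}$, $F_L(s,\xi)=\log\av{e^{\xi X}}_{h=0}$ and
$\kappa_L=d\p(e_1)/(\phi,1)^2\asymp1$.

\begin{corollary}\label{cor:heat}
Suppose $s_1\ge0$ is regular. Along a further subsequence,
$\kappa_L\to\kappa$, and for all $s\le s_1$ the law of $X$ converges to a
law $\rho_s$. The functions $F_L$ converge locally uniformly, and
$\rho_s(dy)\propto e^{\kappa sy^2}\rho_0(dy)$.
\end{corollary}
\begin{proof}
By \eqref{eq:cov} and Proposition~\ref{prop:energy}, in the field
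$h=\xi N^{-3/4}$,
\begin{align*}
 \partial_s\partial_\xi F_L&=N^{-1}\sum_{u\sim v}\Pi(u,v)=2d\p(e_1)\gamma+o(1),\\
 \partial_\xi\av{X^2}&=2N^{-2}\sum_{u,v}\Pi(u,v)=2(\phi,1)^2\gamma+o(1).
\end{align*}
Both sides are bounded on compact sets, and
$0\le F_L\le\xi^2\chi/(2\sqrt N)$ by GHS. Thus $F_L$ has a locally uniform
subsequential limit $F$, which is the logarithmic moment generating function
of laws $\rho_s$. Integrating the two identities shows that $\Phi=e^F$ solves
\[
 \partial_s\Phi=\kappa\{\partial_\xi^2\Phi-V(s)\Phi\},\qquad
 V(s)=\int y^2\,d\rho_s .
\]
So $\Phi\exp(\kappa\int_0^sV)$ is a positive solution of the heat equation.
By Widder's theorem~\cite{Wid} it is the Gaussian convolution of its value
at any earlier time. That convolution multiplies the underlying measure by
$e^{\kappa(s-s')y^2}$ between times $s'<s$.
\end{proof}

\section{The quartic law}\label{sec:quartic}

Let $u_j$ be the $j$th zero-field cumulant of $M$. The tree bound
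\eqref{eq:tree} gives $0\le-u_4\le2N(\chi^+)^4$. We need its analogue at
the next order.

\begin{lemma}\label{lem:six}
For bounded $\beta$, we have $u_6\le CN(\chi^+)^7$.
\end{lemma}
\begin{proof}
We allow arbitrary couplings in $[0,\beta]$, and keep $\chi^+$ as a common
bound on the row sums. For $K\subset\Lambda$ put
$\Phi_K(h)=\log\av{e^{hM}}-\log\av{e^{hM}}^{\setminus K}$, where deleted
spins are omitted from $M$. The field multiplies the weight of a cluster
$K$ avoiding $\g$ by $e^{-2\Phi_K(h)}$. With zero-field measures on the
right, we therefore have
\begin{align*}
 \av{M;M}_h&=\sum_{x,y}\W^{xy,\emptyset}\big[e^{-2\Phi_{\C(x)}(h)}\big],\\
 \av{\sigma_u\sigma_v;M}_h&=\sum_x\W^{ux,\emptyset}
   \big[e^{-2\Phi_{\C(u)}(h)}m_v^{\setminus\C(u)}(h)\big]
   +(\text{$u$ and $v$ exchanged}).
\end{align*}
By \eqref{eq:sw} and \eqref{eq:two},
$\sum_x\W^{ux,\emptyset}[|\C(u)|^j]\le2(\chi^+)^{j+1}$ for $j=0,1,2$.
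By \eqref{eq:del}, $0\le u_2-u_2^{\setminus K}\le C|K|(\chi^+)^2$.
The coefficient of $h^3$ in the second identity, together with
\eqref{eq:tree}, now gives $\partial u_4/\partial J_{uv}\ge-C(\chi^+)^5$.
Lower the couplings touching $K$ to zero and delete the isolated spins.
This yields $u_4^{\setminus K}-u_4\le C|K|(\chi^+)^5$. The coefficient of
$h^4$ in the first identity is
\[
 \frac{u_6}{24}=\sum_{x,y}\W^{xy,\emptyset}
 \Big[\tfrac12\big(u_2-u_2^{\setminus\C(x)}\big)^2
      +\tfrac1{12}\big(u_4^{\setminus\C(x)}-u_4\big)\Big]
 \le CN(\chi^+)^7.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:quartic}
If $\delta$ is small, every limit in Corollary~\ref{cor:heat} has
$\rho_0(dy)\propto e^{-\alpha y^4-by^2/2}dy$, with $0<\alpha\le C$ and
$|b-1/\delta|\le1/(2\delta)$.
\end{proposition}
\begin{proof}
Let $c_4(s)$ be the fourth cumulant of $\rho_s$. For $s\le0$ we have
$\chi^+\le C\chi$, with $C$ depending on $\Theta_0$ but not on $\delta$.
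Thus $0\le-c_4\le CV^4$. By the Lee--Yang theorem~\cite{LY} and Hadamard
factorization, $\av{e^{hM}}=\prod_j(1+h^2/h_j^2)$ with real $h_j$.
Since $0\le\log(1+x)-x+x^2/2\le x^3/3$ for $x\ge0$, Lemma~\ref{lem:six}
gives, for all real $\xi$,
\begin{equation}\label{eq:taylor}
 F(s,\xi)=\tfrac12V\xi^2+\tfrac1{24}c_4\xi^4+O(V^7\xi^6).
\end{equation}
Corollary~\ref{cor:heat} gives $V'=\kappa(2V^2+c_4)$ and $V(0)=\delta$.
Hence $(1/V)'=-2\kappa+O(\kappa V^2)$. For small $\delta$ this implies
$1/V(-t)\ge1/\delta+\kappa t$, and then
\[
 1/V(-t)-2\kappa t\longrightarrow b=1/\delta+O(\delta)\qquad(t\to\infty).
\]

Let $f_t$ be the density of $\rho_0$ convolved with a centred Gaussian of
variance $1/(2\kappa t)$. Expanding the Gaussian kernel and using
$\rho_{-t}\propto e^{-\kappa ty^2}\rho_0$, we obtain
\begin{align*}
 \log\frac{f_t(y)}{f_t(0)}&=-\kappa ty^2+F(-t,2\kappa ty)\\
 &=\{2\kappa^2t^2V(-t)-\kappa t\}y^2
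   +\tfrac1{24}(2\kappa t)^4c_4(-t)y^4+O(y^6/t).
\end{align*}
The quadratic coefficient tends to $-b/2$. The quartic one is bounded and
nonpositive, so it tends to some $-\alpha\le0$ along a sequence of $t$.
As $f_t(y)dy$ converges weakly to $\rho_0$, the density has the stated form.

To exclude $\alpha=0$ we adapt a second-moment argument from~\cite{AF};
see also~\cite[Proposition~1.11]{LPS}. Take $-1\le s\le0$ and $h=0$.
Under the probability measure $\sum_{x,y}\W^{xy}/(N\chi)$, let $K$ be the
cluster of $x$ in the single current, and let $K'$ be an independent copy.
We have
$\partial_\beta\tau(x,y)=\sum_{uv}\W^{xy\triangle uv,\emptyset}[u\ncon v]$.
Adding one unit of current on $uv$ makes that edge a bridge separating $x$
from $y$. Therefore $\mathbb E|K|\ge\beta\,\partial_\beta\log\chi$, and
Cauchy--Schwarz gives
\[
 \mathbb E|K\cap K'|\ge(\mathbb E|K|)^2/N\ge c(\partial_s\log\chi)^2.
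\]
By \eqref{eq:two} and \eqref{eq:regular},
\[
 \mathbb E|K\cap K'|^2\le
 \sum_{u,v}\Big(\frac{2(\chi^+)^2\tau(u,v)}{N\chi}\Big)^2\le C.
\]
The identity in \eqref{eq:tree} now gives
$|u_4|/u_2^2\ge2\mathbb P(K\cap K'\ne\emptyset)\ge c(\partial_s\log\chi)^4$.
If $\alpha=0$, every $\rho_s$ with $s\le0$ is Gaussian. Bounded convergence
then makes $V$ constant on $[-1,0]$, contradicting $V'=2\kappa V^2>0$.
\end{proof}

\section{Tilting across the window}

So far only $s\le0$ is known to be regular. The inequality
$\partial_\beta\chi\le C\chi^2$ cannot extend this to all $s$, since its
solution blows up at a finite value. We use the field instead,
following~\cite{Pei}.

\begin{proposition}\label{prop:cross}
Along a subsequence as in Proposition~\ref{prop:quartic}, every $s>0$
is regular.
\end{proposition}
\begin{proof}
The mean of $\rho_0$ tilted by $e^{\xi y}$ is at most $C(1+\xi^{1/3})$,
because $\alpha>0$. The averaged magnetization is
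$N^{-1/4}\partial_\xi F_L$, and derivatives of convex functions converge
to that of a smooth limit. Lemma~\ref{lem:first} therefore gives the
pointwise bound
\[
 \limsup_LN^{1/4}\max_vm_v(\beta_*,\xi N^{-3/4})\le C(1+\xi^{1/3}).
\]
Choose $Y$ so large that $C(1+(1+2dsY)^{1/3})<Y$. By GHS,
$\partial_\beta m_v\le2d(\max_um_u)\,\partial_hm_v$. Follow the segment
\[
 \beta=\beta_*+tN^{-1/2},\qquad h=\{1+2d(s-t)Y\}N^{-3/4},\qquad0\le t\le s.
\]
For large $L$ it starts with $\max_um_u<YN^{-1/4}$. As long as that
inequality holds, every $m_v$ is nonincreasing in $t$. So it holds at
$t=s$, where $h=N^{-3/4}$. At that point
$\log\av{e^{hM}}_0\le Nh\max_um_u\le Y$, the subscript denoting zero field.
All terms in the expansion of $\av{\sigma_v\sinh(hM)}_0$ are nonnegative,
so
\[
 h\chi_v\le\av{\sigma_v\sinh(hM)}_0=m_v(h)\av{e^{hM}}_0\le Ye^YN^{-1/4}.
\]
Thus $\chi^+\le Ye^Y\sqrt N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
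Combine Corollary~\ref{cor:heat} with Propositions~\ref{prop:quartic}
and~\ref{prop:cross}. Every sequence of boxes has a subsequence along which,
locally uniformly in $s\in\R$, the moment generating function of $X$
converges to that of
\[
 \rho_s(dy)\propto\exp\{-\alpha y^4+(\kappa s-b/2)y^2\}\,dy.
\]
Let $\mathcal S$ be the set of pairs $(\alpha,b)$ that occur. It is bounded,
$b\ge1/(2\delta)$ on it, and the set of subsequential limit laws at $s=0$
is closed. Hence $\mathcal S$ is compact and $\inf_{\mathcal S}\alpha>0$.
Choose $(\alpha_L,b_L)\in\mathcal S$ whose law is closest, in the L\'evy
metric, to that of $X$ at $\beta_*$. Set
\[
 M_L=(4\alpha_L)^{-1/4}N^{3/4},\qquad
 \omega_L=\frac{\sqrt{\alpha_L}}{\kappa_L\sqrt N},\qquad
 \hat\beta_L=\beta_*+\frac{b_L}{2\kappa_L\sqrt N}.
\]
Along each subsequence above, $(\alpha_L,b_L,\kappa_L)\to(\alpha,b,\kappa)$,
and a change of variables gives the limit $\nu_s$ for $M/M_L$ at
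$\hat\beta_L+s\omega_L$. The limit does not depend on the subsequence.
The order of the shift follows from \eqref{eq:shift}, since
$N^{-1/2}=o(L^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Theorem~\ref{thm:law} gives $\chi\asymp\sqrt N$, so the upper bound is
Lemma~\ref{lem:first}. Apply Corollary~\ref{cor:rank} with $U=\emptyset$ and
$f$ proportional to $\phi$. It gives $N^{-1/2}\tau\phi=\vartheta\phi+o(1)$
for a bounded scalar $\vartheta$. For general $0\le f\le1$, the same
corollary and the symmetry of $\tau$ give
\[
 N^{-1/2}(\tau f)(x)=\vartheta\,\phi(x)(\phi,f)+o(1),
\]
uniformly in $x$ and $f$. Taking $f=1$ and averaging over $x$ identifies
$\vartheta=\chi/(\sqrt N(\phi,1)^2)+o(1)$. For each $x$, take $f$ to be the
indicator of the set on which the difference in the theorem is positive,
and then that of its complement. This proves the $\ell^1$ estimate.
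\end{proof}

\end{document}
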